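\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\R}{\mathbb R}

\begin{document}

\title{Uniqueness of Euclidean black holes with axial symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for $n\ge3$ the Hawking--Page metrics are the only $O(n-1)$-invariant Poincar\'e--Einstein fillings of $S^1\times S^{n-1}$. We also show that an $O(n-1)$-invariant Ricci-flat manifold asymptotic to $\R^n\times S^1$ is flat or Schwarzschild. No symmetry along the circle is assumed, and there is no condition on the topology or on the sign of the curvature.
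\end{abstract}

\maketitle

\section{Introduction}

Hawking and Page \cite{HP} discovered that the product $S^1_\beta\times S^2$, where $\beta$ is the length of the circle, can be the conformal infinity of several Einstein metrics. Their examples exist in every dimension $n+1\ge4$ \cite{W2} and belong to the family
\begin{equation}\label{model}
g_{\kappa,\mu}=\frac{dr^2}{V}+V\,d\tau^2+r^2g_{S^{n-1}},\qquad V=1+\kappa r^2-\frac{2\mu}{r^{n-2}},\qquad \kappa\in\{0,1\},
\end{equation}
which satisfies $\Ric=-n\kappa g$. If $\mu=0$, this is a metric of constant curvature on $\R^n\times S^1$, and the period $\beta$ of $\tau$ is arbitrary. If $\mu>0$ and $r_+$ is the positive zero of $V$, it is a complete metric on $\R^2\times S^{n-1}$ precisely when
\begin{equation}\label{period}
\beta=\frac{4\pi r_+}{n\kappa r_+^2+n-2}.
\end{equation}
It is then called the Schwarzschild metric ($\kappa=0$) or the AdS--Schwarzschild metric ($\kappa=1$).

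It is a long-standing question \emph{whether $S^1_\beta\times S^{n-1}$ has any other Poincar\'e--Einstein filling}. Chang, Yang and Zhang \cite{CYZ} proved that a filling is hyperbolic if it is nonpositively curved or if $\beta$ is large. A classification would follow if all Killing fields of the boundary extended to the filling. An extension theorem was stated by Anderson \cite{An}, but Delay \cite{De} has recently shown that extension fails in general, and he notes that it is unproved in dimension four.

The Ricci-flat counterpart asks \emph{whether the Schwarzschild metric is the only non-flat one asymptotic to $\R^n\times S^1$}. For $n=3$ this is a conjecture of Li and Sun (cf.\ \cite[Corollary 11.2]{ADN}). The static case is the classical black hole uniqueness theorem \cite{Is,BM,GIS}. In dimension four there are uniqueness theorems under a circle action with bounded orbits \cite{MS,AADNS}, and Andersson, Dahl and Nilsson \cite{ADN} have settled the toric case. All of these results assume a Killing field asymptotic to $\partial_\tau$.

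We answer both questions for axisymmetric metrics, without such a Killing field. Let $G=O(n-1)$ act on $\R^n=\R^{n-1}\times\R$ through the first factor, on $S^{n-1}$ by restriction, and trivially on $S^1$.

\begin{defi}\label{def}
Let $(X^{n+1},g)$, $n\ge3$, be a complete connected manifold on which $G$ acts by isometries.

(i) It is an \emph{axisymmetric filling} of $S^1_\beta\times S^{n-1}$ if $\Ric=-ng$ and the following holds. $X$ is the interior of a compact $G$-manifold whose boundary is $S^1\times S^{n-1}$ with the above action. For a boundary defining function $x$, the metric $x^2g$ extends smoothly to the boundary, where it induces the conformal class of $d\tau^2+g_{S^{n-1}}$, $\tau\in\R/\beta\mathbb Z$.

(ii) It is an \emph{axisymmetric asymptotically flat instanton} if $\Ric=0$ and the complement of a compact set is equivariantly diffeomorphic to $(\R^n\setminus B)\times S^1$, with
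$$|\nabla_0^j(g-g_0)|=O(r^{-q-j}),\qquad j=0,1,2,\qquad\text{for some } q>n-\tfrac52.$$
Here $B$ is a ball, $g_0$ is the flat product metric, and $r$ is the radius in $\R^n$.
\end{defi}

The Schwarzschild metric has $q=n-2$. For $n=3$, the condition on $q$ is the usual one, $q>1/2$. We prove

\begin{theo}\label{thm-PE}
An axisymmetric filling of $S^1_\beta\times S^{n-1}$ is isometric to the hyperbolic metric $g_{1,0}$ on $\R^n\times S^1_\beta$, or to an AdS--Schwarzschild metric satisfying \eqref{period}.
\end{theo}

\begin{theo}\label{thm-AF}
An axisymmetric asymptotically flat instanton is isometric to a flat product $\R^n\times S^1$ or to a Schwarzschild manifold.
\end{theo}

Thus there are exactly three, two or one axisymmetric fillings, according as $\beta$ is less than, equal to, or greater than $2\pi/\sqrt{n(n-2)}$. For $n=4$, Theorem \ref{thm-AF} says that Witten's bubble of nothing \cite{W1} is the only non-flat instanton of the Kaluza--Klein vacuum with $O(3)$ symmetry. For $n=3$, the hypothesis is a single rotational Killing field together with a reflection that reverses it.

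The orbit space is three-dimensional. We give it the optical metric (cf.\ \cite{GW}), which is the quotient metric divided by the square of the orbit radius. The main step is to show that its sectional curvature is at least $-1$. The argument is modelled on the pinching estimate of Hamilton and Ivey for three-dimensional Ricci flow \cite{Ha,Iv}. In the Poincar\'e--Einstein case, this bound forces one component of the boundary stress tensor to be subharmonic on a torus, and we conclude by Biquard's unique continuation theorem \cite{Bi}. In the Ricci-flat case, it gives a sign to a divergence identity, which we use as Robinson used his in the static problem \cite{Ro}.

The asymptotic condition in Theorem \ref{thm-AF} cannot be dropped: the periodic Schwarzschild metrics \cite{My,KN} are complete, Ricci-flat and $O(2)$-invariant. The Riemannian Kerr metrics do not contradict the theorem, since their ends are twisted and no reflection reverses the rotation alone. Finally, we stress that $G$ is assumed to act on all of $X$. We do not settle the two questions for metrics with no symmetry.

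\section{Geometry of the orbit space}

In this section and the next, $(X,g)$ is as in either part of Definition \ref{def}, and $\Ric=-n\kappa g$. Put $m=n-2\ge1$, so that $G=O(m+1)$. The principal isotropy group is $H=O(m)$, because this is so near infinity. Let $K_{ab}$ be the Killing fields given by the standard basis of $\mathfrak{so}(m+1)$, and define
$$u=\Big(\frac1m\sum_{a<b}|K_{ab}|^2\Big)^{1/2},\qquad Z=\{u=0\},\qquad \Omega=X\setminus Z.$$

\begin{lem}\label{structure}
Near each point of $\Omega$, the metric is a warped product $g=g_M+u^2g_{S^m}$ over a $3$-manifold $M$, with fibres contained in the orbits. At each point of $Z$, the group $G$ acts on the tangent space as on $\R^{m+1}\oplus\R^2$, trivially on the second summand. In particular, $\Omega$ is connected.
\end{lem}

\begin{proof}
Every isotropy group contains a conjugate of $H$. Let $y\in\Omega$. Since $SO(m)$ is a maximal connected subgroup of $SO(m+1)$, we have $\dim G_y=\dim H$. So the generic orbits of the slice representation are finite, and its principal isotropy group is its kernel. We may assume that this kernel is $H$. Now $H$ acts on the tangent space of the orbit by the standard representation, which is irreducible and has no fixed vector. Hence the fixed set $M$ of $H$ near $y$ is three-dimensional and orthogonal to the orbits. The natural map $M\times G/H\to X$ gives the warped product.

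If $y\in Z$, then $G_y=G$, and every vector in $T_yX$ is fixed by a conjugate of $H$. A nontrivial irreducible summand $W$ is therefore a space of spherical harmonics on $S^m$ of some degree $d\ge1$, all of whose elements are zonal. This gives $\dim W\le m+1$, so $d=1$ or $m=1$. There is only one such summand, since two zonal harmonics with generic axes are not fixed by a common conjugate of $H$. When $m=1$, the principal isotropy group of $W$ has order $2d$, so again $d=1$.
\end{proof}

On each local quotient $M$ we set
$$h=u^{-2}g_M,\qquad v=u^{-1},\qquad w=\nabla\log v,\qquad E=\Big(\frac{R_h}{2}+1\Big)h-\Ric_h,\qquad t=\tr E.$$
From now on, derivatives, norms and traces refer to $h$ unless marked otherwise. Let $\lambda_1\le\lambda_2\le\lambda_3$ be the eigenvalues of $E$, with orthonormal eigenvectors $e_i$. The plane orthogonal to $e_i$ has curvature $\lambda_i-1$. We write
$$\sigma=\lambda_1\lambda_2+\lambda_1\lambda_3+\lambda_2\lambda_3=\tfrac12(t^2-|E|^2).$$
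The functions $\lambda_i$, $t$ and $\sigma$ are globally defined on $\Omega$.

The next lemma rewrites the equations of an Einstein warped product (cf.\ \cite{CSW}) in terms of $h$.

\begin{lem}\label{equations}
We have $\dv E=0$ and
\begin{gather}
\frac{\nabla^2v}{v}=\nabla w+w\otimes w=h-\frac{th-E}{m+1},\label{hess}\\
|w|^2=|du|_g^2=1+\kappa u^2-\frac{2t}{(m+1)(m+2)},\label{first}\\
\nabla_iE_{jl}-\nabla_jE_{il}=m(w_iE_{jl}-w_jE_{il})-(Ew)_ih_{jl}+(Ew)_jh_{il},\label{codazzi}\\
\nabla t=mtw-(m+2)Ew,\label{gradt}\\
\dv(Ew)=t-\frac{2\sigma}{m+1}-E(w,w),\label{divEw}\\
\Delta t=(m-1)\langle w,\nabla t\rangle+2(m-1)t-\frac{(m-2)t^2+(m+2)|E|^2}{m+1}.\label{lapt}
\end{gather}
\end{lem}

\begin{proof}
The contracted Bianchi identity gives $\dv E=0$. Since $g=v^{-2}(h+g_{S^m})$, the Einstein equation along the sphere is
$$m-1+\frac{\Delta v}{v}-(m+2)|w|^2=-(m+2)\kappa u^2.$$
Subtracting it from the equation along $M$ gives $\Ric_h+(m+1)\nabla^2v/v=(m-1)h$. As $\Ric_h=(t-2)h-E$, we obtain \eqref{hess}, and then \eqref{first}.

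Put $S=th-E$. For $\{i,j,k\}=\{1,2,3\}$ we have $R(e_i,e_j)Y=(\lambda_k-1)(Y_je_i-Y_ie_j)$. Commuting the third derivatives of $v$ in \eqref{hess}, we find, with no summation,
$$\nabla_iS_{jk}=\nabla_jS_{ik},\qquad \nabla_iS_{jj}-\nabla_jS_{ij}=(m\lambda_k-\lambda_i)w_i.$$
Because $\dv E=0$, the left side of the second equation equals $\nabla_iE_{kk}-\nabla_kE_{ik}$. These are the components of \eqref{codazzi}, and \eqref{gradt} is its trace. Equation \eqref{divEw} follows from \eqref{hess} and $\langle E,S\rangle=2\sigma$. Taking the divergence of \eqref{gradt} gives \eqref{lapt}.
\end{proof}

For a filling, let $x$ be the geodesic defining function of the boundary metric $d\tau^2+g_{S^{n-1}}$. It is $G$-invariant, and near the boundary $g=x^{-2}(dx^2+g_x)$. The Taylor coefficients of $g_x$ of order less than $n$, and the trace of the coefficient of order $n$, depend only on the boundary metric \cite{FG}. Comparison with the hyperbolic metric $g_0=g_{1,0}$ therefore gives
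\begin{equation}\label{FG}
g_x=\Big(1+\frac{x^2}{4}\Big)^2d\tau^2+\Big(1-\frac{x^2}{4}\Big)^2g_{S^{n-1}}+x^nT+O(x^{n+1}),
\end{equation}
where $T$ is a smooth, invariant, trace-free tensor on the boundary. For $g_{1,\mu}$ one has
\begin{equation}\label{Tmodel}
T=\frac{2\mu}{n}\big(g_{S^{n-1}}-(n-1)d\tau^2\big).
\end{equation}

\begin{lem}\label{decay}
The norm $|E|$ tends to zero at every point of $Z$. Near infinity, uniformly on $\Omega$, we have $|E|=O(x^{n-2})$ for a filling and $|E|=O(r^{-q})$ for an instanton. Consequently $\{|E|\ge\varepsilon\}$ is a compact subset of $\Omega$ for every $\varepsilon>0$.
\end{lem}

\begin{proof}
Let $U$ be a $g$-unit vector tangent to the orbit. On horizontal vectors, the curvature endomorphism $\mathcal R=R^g(\cdot,U)U$ equals $-u^{-1}\nabla^2_gu$. Writing \eqref{hess} in the metric $g_M$ and using \eqref{first}, we get, as endomorphisms,
\begin{equation}\label{Eformula}
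E=\frac{n-2}{n}\,t\,I+(n-1)u^2(\mathcal R+\kappa I),\qquad t=\frac{n(n-1)}2\big(1+\kappa u^2-|du|_g^2\big).
\end{equation}
Near infinity we compare $g$ with the model $g_0$. Near a point of $Z$ we take for $g_0$ the flat metric in normal coordinates. Let $u_0$ be the orbit radius of $g_0$. Then $u=u_0|U_0|_g$, where $U_0$ is a $g_0$-unit vertical field that is $g_0$-parallel in the horizontal directions. Hence
$$\big||du|_g^2-|du_0|_{g_0}^2\big|\le C\big(|du_0|^2|g-g_0|+u_0|du_0||\nabla_0g|+u_0^2|\nabla_0g|^2\big),$$
with $g_0$-norms on the right. At a point of $Z$ this gives $|du|_g\to1$, and so $E\to0$.

Near infinity, both expressions in \eqref{Eformula} vanish for $g_0$. For an instanton, $u_0\le r$, $|du_0|=1$ and $\mathcal R=O(r^{-q-2})$. For a filling, $u_0$ and $|du_0|$ are $O(x^{-1})$, while $g-g_0$ and its first two $g_0$-derivatives are $O(x^n)$. The estimates follow.
\end{proof}

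\section{Positivity of the tensor $E$}

We first treat the trace.

\begin{lem}\label{trace}
Either $t>0$ on $\Omega$, or $E\equiv0$.
\end{lem}

\begin{proof}
Since $|E|^2\ge t^2/3$, we have $(m-2)t^2+(m+2)|E|^2\ge\frac43(m-1)t^2\ge0$. So \eqref{lapt} gives
$$\Delta t-(m-1)\langle w,\nabla t\rangle-2(m-1)t\le0.$$
By Lemma \ref{decay} and the strong maximum principle, $t>0$ or $t\equiv0$. In the second case \eqref{lapt} gives $E\equiv0$.
\end{proof}

The function $\lambda_1$ need not be smooth, so we construct an upper barrier for it.

\begin{lem}\label{barrier}
Fix a point $y$ and an eigenframe at $y$, and put $w^\perp=w_2e_2+w_3e_3$. There is a smooth function $\ell\ge\lambda_1$ near $y$, with $\ell(y)=\lambda_1(y)$, such that at $y$
\begin{equation}\label{lapl}
\begin{split}
\Delta\ell={}&\big\langle(m+1)w-4w^\perp,\nabla\ell\big\rangle+2(m-1)(1+|w^\perp|^2)\lambda_1\\
&+\frac{2}{m+1}\big(\lambda_1(\lambda_2+\lambda_3)-m\lambda_2\lambda_3-m\lambda_1^2\big).
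\end{split}
\end{equation}
\end{lem}

\begin{proof}
By \eqref{codazzi},
\begin{equation}\label{mixed}
\nabla_1E_{1i}=\nabla_iE_{11}+(\lambda_i-m\lambda_1)w_i,\qquad i=2,3.
\end{equation}
Apply $\nabla^i$ to \eqref{codazzi} and take $j=l=1$. Commuting derivatives and using $\dv E=0$, we have
$$\nabla^i\nabla_1E_{i1}=(\lambda_3-1)(\lambda_1-\lambda_2)+(\lambda_2-1)(\lambda_1-\lambda_3).$$
By \eqref{mixed}, the right side of \eqref{codazzi} contributes
$$(m+1)\nabla_wE_{11}+\sum_{i=2,3}(m\lambda_1-\lambda_i)(\nabla_iw_i-w_i^2).$$
Also $\nabla_iw_i=1-\frac{t-\lambda_i}{m+1}-w_i^2$ by \eqref{hess}. Adding, we obtain
\begin{equation}\label{lapE}
\begin{split}
(\Delta E)_{11}={}&(m+1)\nabla_wE_{11}+2(m-1)\lambda_1+2\sum_{i=2,3}(\lambda_i-m\lambda_1)w_i^2\\
&+\frac{2}{m+1}\big(\lambda_1(\lambda_2+\lambda_3)-m\lambda_2\lambda_3-m\lambda_1^2\big).
\end{split}
\end{equation}

Now extend $e_1$ to a unit field $e$ with $\nabla_{e_1}e=-w^\perp$ and $\nabla_{e_2}e=\nabla_{e_3}e=0$ at $y$. Put $\ell=E(e,e)$. At $y$ we have $\nabla_i\ell=\nabla_iE_{11}$ and $\langle e,\Delta e\rangle=-|w^\perp|^2$. Thus
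$$\Delta\ell=(\Delta E)_{11}-4\sum_{i=2,3}w_i\nabla_1E_{1i}+2\sum_{i=2,3}(\lambda_i-\lambda_1)w_i^2.$$
Substituting \eqref{mixed} and \eqref{lapE} gives \eqref{lapl}.
\end{proof}

\begin{prop}\label{pinching}
$E\ge0$ on $\Omega$. That is, $h$ has sectional curvature at least $-1$.
\end{prop}

\begin{proof}
Suppose first that $m=1$. The last term of \eqref{lapl} is then $-(\lambda_2-\lambda_1)(\lambda_3-\lambda_1)\le0$. So $\Delta\lambda_1\le2|w||\nabla\lambda_1|$ in the barrier sense. By the strong maximum principle for barriers \cite{Ca}, $\lambda_1$ cannot attain a negative minimum unless it is constant. Lemma \ref{decay} then gives $\lambda_1\ge0$.

Now let $m\ge2$, and put
$$\alpha=\frac{m-1}{m},\qquad s=1+t\ge1,\qquad \phi=-\lambda_1.$$
Suppose that $\phi>0$ somewhere. By Lemma \ref{decay}, $\phi s^{-\alpha}$ attains a positive maximum at some point $y$. With $\ell$ from Lemma \ref{barrier}, the smooth function $\log(-\ell)-\alpha\log s$ has a local maximum at $y$. By \eqref{gradt}, at this point
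$$\nabla\log(-\ell)=\alpha\nabla\log s=\alpha\sum_i\vartheta_iw_ie_i,\qquad \vartheta_i=\frac{mt-(m+2)\lambda_i}{s}.$$
Computing the Laplacian by \eqref{lapl} and \eqref{lapt}, we get $0\ge\mathrm I+\mathrm{II}$, where
\begin{align*}
\mathrm I&=\big(2\alpha\vartheta_1+\alpha(1-\alpha)\vartheta_1^2\big)w_1^2+\sum_{i=2,3}\big(2(m-1)-2\alpha\vartheta_i+\alpha(1-\alpha)\vartheta_i^2\big)w_i^2,\\
\mathrm{II}&=2(m-1)\Big(1-\frac{\alpha t}{s}\Big)+\frac{2\mathcal B}{m+1}+\frac{\alpha}{m+1}\cdot\frac{(m-2)t^2+(m+2)|E|^2}{s},\\
\mathcal B&=\lambda_2+\lambda_3+\frac{m\lambda_2\lambda_3}{\phi}+m\phi.
\end{align*}
We have $\vartheta_1>0$. For $i=2,3$, the coefficient of $w_i^2$ is at least $2(m-1)-\frac{\alpha}{1-\alpha}=m-1$. Hence $\mathrm I\ge0$.

The first term of $\mathrm{II}$ is at least $2(m-1)(1-\alpha)=2\alpha$. If $\lambda_2\ge0$, the other two terms are nonnegative, so $\mathrm{II}>0$. If $\lambda_2<0$, put $z=\lambda_2+\lambda_3=t+\phi>0$. Then $\lambda_2\ge-\phi$ and $z\le\lambda_3\le z+\phi$. It follows that
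$$\mathcal B\ge-(m-1)z=-m\alpha z,\qquad |E|^2\ge z^2.$$
Using $a^2/s\ge2a-s$ for $a=t$ and $a=z$, we find
\begin{align*}
\mathrm{II}&\ge2\alpha+\frac{\alpha}{m+1}\big((m-2)(2t-s)+(m+2)(2z-s)-2mz\big)\\
&=2\alpha+\frac{\alpha}{m+1}(4\phi-2m)>0.
\end{align*}
In both cases we have a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm-PE}}

Write $g_{S^{n-1}}=d\theta^2+\sin^2\theta\,g_{S^m}$, and let $A=S^1_\beta\times(0,\pi)$ be the annulus with coordinates $(\tau,\theta)$. By invariance, the tensor $T$ in \eqref{FG} has the form
$$T=T_A+p\,\sin^2\theta\,g_{S^m},\qquad \tr_{d\tau^2+d\theta^2}T_A=-mp,$$
where $T_A$ is a tensor and $p$ is a function on $A$.

Take a great circle of $S^{n-1}$ through the poles and a constant unit vector $U\in\R^n$ orthogonal to its plane. Along this circle $p=T(U,U)$, and a reflection in $G$ reverses the circle while fixing $U$. Thus $p$ extends to a smooth function on the torus $S^1_\beta\times\R/2\pi\mathbb Z$ that is even in $\theta$.

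\begin{lem}\label{expansion}
Over $A$, both $h$ and $v$ extend smoothly to $\{x=0\}$, and $E=O(x^m)$. Let $a$ be a unit vector for $d\tau^2+d\theta^2$, and let $a^\perp$ be its rotation by a right angle. Then, locally uniformly on $A$,
\begin{align}
\frac{E(a^\perp,a^\perp)}{h(a^\perp,a^\perp)}&=\frac{n(n-1)}{2}\big(p-T(a,a)\big)x^m\sin^2\theta+O(x^{m+1}),\label{Eexp}\\
t&=\frac{n^2(n-1)}{2}\,p\,x^m\sin^2\theta+O(x^{m+1}).\label{texp}
\end{align}
\end{lem}

\begin{proof}
By \eqref{FG}, $x^2u^2=\sin^2\theta\,\big((1-x^2/4)^2+px^n+O(x^{n+1})\big)$. So $v=x/\sin\theta+O(x^3)$, and
$$h=h_0+\frac{x^n}{\sin^2\theta}\big(T_A-p(dx^2+d\tau^2+d\theta^2)\big)+O(x^{n+1}).$$
Here $h_0$ is the optical metric of $g_{1,0}$. It has constant curvature $-1$ and equals $\sin^{-2}\theta\,(dx^2+d\tau^2+d\theta^2)$ at $x=0$.

The curvature tensors of $h$ and $h_0$ differ by $O(x^{n-2})$. The terms of exactly this order come from $-\frac12\partial_x^2$ applied to the tangential components of $h-h_0$. This gives \eqref{Eexp} for the plane spanned by $\partial_x$ and $a$. It also gives $E(\partial_x,\partial_x)=O(x^{m+1})$. Taking the trace and using $\tr T_A=-mp$, we get \eqref{texp}.
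\end{proof}

Next we use the positivity of $E$ to determine $T$.

\begin{lem}\label{stress}
The function $p$ is a nonnegative constant, and $T=p\,(g_{S^{n-1}}-(n-1)d\tau^2)$.
\end{lem}

\begin{proof}
By \eqref{texp} and Lemma \ref{trace}, $p\ge0$. Near a point of $A$ where $p>0$, the function
$$\zeta=-\frac1n\log\frac{t}{v^m}$$
is smooth up to $\{x=0\}$. Its boundary value is
\begin{equation}\label{zeta0}
\zeta_0=-\frac1n\log p-\log\sin\theta+\text{const}.
\end{equation}
By \eqref{gradt}, $\nabla\zeta=Ew/t$ and $\nabla\log t=mw-n\nabla\zeta$. Hence \eqref{divEw} gives
\begin{equation}\label{zeta}
\Delta\zeta=1-\frac{2\sigma}{(n-1)t}-(n-1)\langle w,\nabla\zeta\rangle+n|\nabla\zeta|^2.
\end{equation}

We restrict this equation to the boundary. By \eqref{hess} and \eqref{first}, $\nabla^2v=O(v)$, and $|\nabla v|=1$ at $x=0$. So the boundary is totally geodesic for $h$. If $d$ is the $h$-distance to it, then $v=d+O(d^3)$ and $\nabla v=\nabla d+O(d^2)$. Since $\sigma/t=O(x^m)$, equation \eqref{zeta} shows that $\langle w,\nabla\zeta\rangle$ is bounded. Therefore $\partial_d\zeta=0$ on the boundary, and
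$$\langle w,\nabla\zeta\rangle\to b:=\partial_d^2\zeta|_{d=0},\qquad \Delta\zeta\to\Delta_A\zeta_0+b.$$
Here $\Delta_A=\sin^2\theta\,(\partial_\tau^2+\partial_\theta^2)$ is the Laplacian of the metric induced by $h$. Thus
$$\Delta_A\zeta_0=1-n\big(b-|\nabla\zeta_0|^2\big).$$
Since $\Delta_A(-\log\sin\theta)=1$, we obtain from \eqref{zeta0}
\begin{equation}\label{logp}
\sin^2\theta\,(\partial_\tau^2+\partial_\theta^2)\log p=n^2\big(b-|\nabla\zeta_0|^2\big).
\end{equation}

Let $\widehat E$ be the boundary value of $E/t$. By Proposition \ref{pinching}, it is nonnegative with trace one. Moreover $\langle w,\nabla\zeta\rangle=E(w,w)/t\ge0$, and $E(w,\xi)^2\le E(w,w)E(\xi,\xi)$ for every $\xi$. Dividing by $t^2$ and passing to the boundary, we get, for $h$-unit vectors $\xi$ tangent to $A$,
\begin{equation}\label{CS}
\langle\nabla\zeta_0,\xi\rangle^2\le b\,\widehat E(\xi,\xi)\le b.
\end{equation}
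So the right side of \eqref{logp} is nonnegative. It follows that $(\partial_\tau^2+\partial_\theta^2)p\ge0$ wherever $p>0$ in $A$. The same holds at the zeros of $p$, which are minima. By evenness and continuity, $p$ is subharmonic on the whole torus. Hence it is constant.

If $p=0$, then $0\le E\le th$ and \eqref{texp} give $E=O(x^{m+1})$, so $T=0$ by \eqref{Eexp}.

If $p>0$, then $b=|\nabla\zeta_0|^2$ by \eqref{logp}. For $\theta\ne\pi/2$, the vector $\nabla\zeta_0$ is a nonzero multiple of $\partial_\theta$. Taking $\xi$ in this direction in \eqref{CS}, we get $\widehat E(\xi,\xi)=1$, and so $\widehat E=\xi\otimes\xi$. Dividing \eqref{Eexp} by \eqref{texp} now gives $p-T(a,a)=np\,d\tau(a)^2$. This is the stated formula for $T$.
\end{proof}

To pass from the boundary to all of $X$, we use two known results.
\begin{itemize}
\item[(a)] Two asymptotically hyperbolic Einstein metrics with the same smooth boundary metric and the same coefficient of $x^n$ in $g_x$ agree near the boundary, up to a diffeomorphism that is the identity on the boundary \cite[Th\'eor\`eme 1]{Bi}.
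\item[(b)] Einstein metrics are real analytic \cite{DK}. An isometry between connected open subsets of two complete, simply connected, analytic Riemannian manifolds extends to a global isometry \cite[Chapter VI, \S6]{KoN}.
\end{itemize}
Theorem \ref{thm-PE} is a consequence of the next lemma.

\begin{lem}
Let $\mu=np/2$. If $\mu=0$, then $X$ is $(\R^n\times S^1_\beta,g_{1,0})$. If $\mu>0$, then \eqref{period} holds and $X$ is $(\R^2\times S^{n-1},g_{1,\mu})$.
\end{lem}

\begin{proof}
By Lemma \ref{stress}, \eqref{Tmodel} and (a), a collar $N=\{x<x_0\}$ of $X$ carries the metric $g_{1,\mu}$, with $\tau$ of period $\beta$. Let $Y$ be hyperbolic space if $\mu=0$, and the complete AdS--Schwarzschild manifold of mass $\mu$ if $\mu>0$. By (b), the universal cover of $X$ is $Y$. Under this identification, a generator of $\pi_1(N)=\mathbb Z$ acts by the deck transformation $\gamma:\tau\mapsto\tau+\beta$.

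If $\mu>0$, then $\gamma$ fixes the sphere $\{r=r_+\}$, so it is the identity. In both cases $N$ lifts injectively to the covering $Y/\langle\gamma\rangle$ of $X$, and its image is the neighbourhood $\{x<x_0\}$ of infinity. For $\mu>0$, injectivity gives \eqref{period}. The complement of the image is compact, whereas any other component of the preimage of $N$ would have infinite volume. So the covering has one sheet, and $X=Y/\langle\gamma\rangle$.
\end{proof}

\section{Proof of Theorem \ref{thm-AF}}

Now $\kappa=0$. If $E\equiv0$, then $h+g_{S^m}$ is locally conformally flat, so the Ricci-flat metric $g$ is flat. As $X$ has volume growth of order $n$, it is a flat $\R^n$-bundle over a circle. Its asymptotic cone is $\R^n$ divided by the closure of the holonomy group. This cone is $\R^n$ by Definition \ref{def}, so $X=\R^n\times S^1$.

By Lemma \ref{trace}, we may therefore assume that $t>0$. We begin with a divergence identity for the cofactor tensor $P=E^2-tE+\sigma h$.

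\begin{lem}\label{identity}
We have
$$\dv(u^{2m}Pw)=-\frac{u^{2m}}{m+1}\,\Theta,\qquad\text{where}\quad \Theta=\frac{m}{m+2}\,t\sigma-3\det E\ge0.$$
\end{lem}

\begin{proof}
From $\dv E=0$, \eqref{codazzi} and \eqref{gradt}, we get
\begin{align*}
\dv(E^2)&=\tfrac12\nabla|E|^2+(m-1)E^2w+tEw-m|E|^2w,\\
\dv(tE)&=mtEw-(m+2)E^2w,\\
\nabla\sigma&=mt^2w-(m+2)tEw-\tfrac12\nabla|E|^2.
\end{align*}
Hence $\dv P=(2m+1)Pw-\sigma w$. Also $\tr P=\sigma$, $\langle P,E\rangle=3\det E$ and $\nabla u=-uw$. So \eqref{hess} gives
$$\dv(u^{2m}Pw)=u^{2m}\Big(\sigma(1-|w|^2)-\frac{t\sigma-3\det E}{m+1}\Big).$$
The identity now follows from \eqref{first}. Since $E\ge0$, we have $t\sigma\ge9\det E$. As $m/(m+2)\ge1/3$, this gives $\Theta\ge0$.
\end{proof}

\begin{lem}\label{rank}
$E$ has rank one everywhere on $\Omega$.
\end{lem}

\begin{proof}
Locally $u^{-m-3}dV_g=dV_h\,dV_{S^m}$, so we may integrate by parts on $\Omega$ with this measure. Note that $|w|\le1$ by \eqref{first}, and that $|d\eta|_h=u|d\eta|_g$. For an invariant cutoff function $\eta\ge0$ with compact support in $\Omega$, Lemma \ref{identity} gives
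\begin{equation}\label{cutoff}
\int_X\eta\,u^{m-3}\Theta\,dV_g\le C\int_Xu^{m-2}|E|^2|d\eta|_g\,dV_g.
\end{equation}
Take $\eta=\chi(u/\delta)(1-\chi(r/L))$, where $\chi$ increases from $0$ to $1$ on $[1,2]$.

For fixed $L$, the set $\{u\le2\delta,\ r\le2L\}$ has volume $O(\delta^{m+1})$ by Lemma \ref{structure}. So the derivative of the first factor contributes at most $C\delta^{2m-2}\sup|E|^2$, with the supremum taken over this set. By Lemma \ref{decay}, this tends to zero with $\delta$. The derivative of the second factor contributes at most
$$CL^{-2q-1}\int_{L\le r\le2L}u^{m-2}\,dV_g\le CL^{2n-5-2q}.$$
This tends to zero as $L\to\infty$, because $q>n-\frac52$. Hence $\Theta\equiv0$.

If $m\ge2$, then $\Theta\ge(\frac{m}{m+2}-\frac13)t\sigma$, so $\sigma\equiv0$. If $m=1$, then $t\sigma=9\det E$, so at each point either $\sigma=0$ or $E=\frac t3h$. Since $t>0$, these conditions define disjoint closed subsets of $\Omega$, and one of them holds everywhere. The second would make $t$ constant, as $\dv E=0$, contrary to Lemma \ref{decay}. Thus $\sigma\equiv0$ in all cases. Together with $E\ge0$ and $t>0$, this proves the lemma.
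\end{proof}

It remains to identify the metric.

\begin{lem}
If $E$ has rank one, then $X$ is a Schwarzschild manifold.
\end{lem}

\begin{proof}
Locally write $E=t\,e\otimes e$ with $|e|=1$, and put $\psi=\langle w,e\rangle$. From $\dv E=0$ we get $\nabla_ee=0$. Evaluating \eqref{codazzi} on $(a,e,a')$ with $a,a'\perp e$ gives $\langle\nabla_ae,a'\rangle=\psi\langle a,a'\rangle$. Hence
$$\nabla e=\psi\,(h-e\otimes e).$$
So $e=\nabla s$ for a local function $s$. By \eqref{hess}, $d\psi=(1-\psi^2)ds$. Therefore $\psi=f'/f$ for a positive function $f(s)$ with $f''=f$, and
$$h=ds^2+f^2h_\Sigma$$
for a metric $h_\Sigma$ on a surface $\Sigma$.

The function $\rho=uf$ does not depend on $s$. With $g_\Sigma=\rho^2h_\Sigma$, we have
\begin{equation}\label{warp}
g=g_\Sigma+\rho^2\cdot f^{-2}(ds^2+g_{S^m}).
\end{equation}
The metric $f^{-2}(ds^2+g_{S^m})$ has constant curvature $c=f^2-f'^2$. Integrating \eqref{gradt} gives $t=c_1\rho^{-m}f^{-2}$ for a constant $c_1>0$. Since $|w|^2=\psi^2+f^{-2}|d\rho|^2_{g_\Sigma}$, equation \eqref{first} becomes
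$$|d\rho|^2_{g_\Sigma}=c-\frac{2c_1}{(m+1)(m+2)}\,\rho^{-m}.$$
In particular $c>0$. After multiplying $f$ by a constant, we have $c=1$ and $|d\rho|^2_{g_\Sigma}=V(\rho)$, where $V(\rho)=1-2\mu\rho^{2-n}$ with $\mu>0$.

The function $\rho$ is not constant, since a product with a round sphere of dimension at least two is not Ricci-flat. The equation $\Ric=0$ along $\Sigma$ in \eqref{warp} says that the Hessian of $\rho$ is a multiple of $g_\Sigma$. Near a point where $d\rho\ne0$, it follows that $g_\Sigma=V^{-1}d\rho^2+V\,d\tau^2$. So $g=g_{0,\mu}$ on an open set.

By (b), $X$ is the quotient of the Schwarzschild manifold by a finite subgroup $\Gamma$ of its isometry group $O(2)\times O(n)$, acting freely. The asymptotic cone of this quotient is $\R^n/\Gamma'$, where $\Gamma'$ is the image of $\Gamma$ in $O(n)$. The asymptotic cone of $X$ is $\R^n$, so comparing the volumes of unit balls shows that $\Gamma'$ is trivial. Then $\Gamma$ fixes the sphere $\{r=r_+\}$, and hence is trivial. This proves the lemma and Theorem \ref{thm-AF}.
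\end{proof}

\end{document}
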